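\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\ve}{\varepsilon}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\fp}{\operatorname{f.p.}}

\begin{document}
\title{A formula for all Shalika germs of unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

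\begin{abstract}
We give a formula for the Shalika germs of a $p$-adic unitary group, valid for every nilpotent orbit, every regular semisimple element, every quadratic extension and every residue characteristic. A stable germ is an explicit root of unity times an integral of Selberg type over spaces of monic polynomials. An individual germ is a signed average of products of two stable ones. At the elements of half-integral depth where Tsai computed the germs for two Jordan blocks, we evaluate the integral for all hook orbits in terms of Frobenius eigenvalues of a hyperelliptic curve. We also deduce Assem's conjectures on stability and endoscopic transfer of nilpotent orbital integrals for all unitary groups.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

We first recall Shalika germs and what is known about them. We then define a family of integrals, state the formula, and list its consequences.

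Let $F$ be a non-archimedean local field of characteristic $0$, with ring of integers $\oo$, uniformizer $\pi$ and residue field $k$ of order $q$. Let $E/F$ be any quadratic extension and $\eta$ the associated character of $F^\times$. Let $V$ be either of the two hermitian spaces of dimension $n$. We work with the space $\h(V)$ of self-adjoint operators, which differs from $\operatorname{Lie}U(V)$ by a scalar of trace zero. A stable regular semisimple class is determined by its characteristic polynomial $p$, a separable element of the space $\CP_n$ of monic polynomials of degree $n$ over $F$.

Write $J(X,\varphi)$ for orbital integrals, normalized as in Appendix \ref{norm}. By Shalika \cite{Sh} there are unique homogeneous functions $\Gamma_\CO$, the {\bf Shalika germs}, indexed by the nilpotent orbits, such that
\begin{equation}\label{Shalika}
J(X,\varphi)=\sum_\CO\Gamma_\CO(X)J(\CO,\varphi)
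\end{equation}
for $\varphi\in C_c^\infty(\h(V))$ and $X$ near $0$. The stable germ $\Gamma^{st}_\CO(p)$ is the sum of $\Gamma_\CO(X)$ over the conjugacy classes in $\h(V)$ with characteristic polynomial $p$.

Following the method of Langlands and Shelstad \cite{LS}, Hales \cite{H1} expressed subregular germs as principal value integrals. In \cite{H2} he found that at certain elements they count points on hyperelliptic curves. Tsai \cite{T1} extended this to orbits with two Jordan blocks. In his theorem $E/F$ is ramified, $q$ is odd, and $p\in\oo[x]$ has separable reduction $\bar p$. The stable germ of type $(n-m,m)$ is then an elementary symmetric function of sums of Frobenius eigenvalues of the curve $y^2=\bar p(x)$. For other orbits there is an algorithm in large residue characteristic \cite{T2}, but we know of no formula. For $\mathrm{GL}_n$, the germs of tame elements are computed in \cite{W1,KT}.

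Here is our integral. Fix an additive character $\psi$ of $F$ with conductor $\oo$, and let $\gamma$ be the Weil index of $\psi\circ\Nm_{E/F}$, so that $\gamma^2=\eta(-1)$. For an \'etale $F$-algebra $K$ with self-dual measure and a character $\chi$ of $F^\times$, consider Tate's gamma factor
\[\mathsf G_K(\chi)=\int_K\chi(\Nm z)\,\psi(\tr z)\,\frac{dz}{|\Nm z|}.\]
For $f$ monic put $R(f,h)=\prod_{f(z)=0}h(z)$, $D(f)=R(f,f')$ and $K_f=F[x]/f$. For a small complex number $s$ put
\[a=\eta\,|\cdot|^{-s},\qquad w(f)=\mathsf G_{K_f}(a^{-1})\,a(D(f))^{-1}\,|D(f)|^{-1/2}.\]
Let $\lambda=(\lambda_1\ge\dots\ge\lambda_r)$ be a partition of $n$ and $m_i=\lambda_{i+1}+\dots+\lambda_r$. With $f_0=p$, define
\begin{equation}\label{Z}
Z_\lambda(p,s)=\fp\int_{\CP_{m_1}\times\dots\times\CP_{m_{r-1}}}\ \prod_{i=1}^{r-1}a\big(R(f_i,f_{i-1})\big)\,w(f_i)\,df_i .
\end{equation}
The finite part has its usual meaning. The integral over the polynomials whose roots have absolute value at most $q^N$ is, for large $N$, a constant plus growing exponentials in $N$, and we keep the constant. The weight $w(f)$ has a pole at $s=0$ when a factor of $K_f$ contains $E$, which is why we need the parameter $s$.

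Let $c_1\ge c_2\ge\cdots$ be the column lengths of $\lambda$, and $n(\lambda)=\sum m_i=\sum\binom{c_j}2$. A nilpotent orbit $\CO$ of type $\lambda$ is represented by multiplication by $x$ on $\bigoplus_i E[x]/x^{\lambda_i}$, where the $i$-th summand carries $d_i\in F^\times$ times the coefficient of $x^{\lambda_i-1}$ in $u\bar v$. For each column length $c$, the sign $\ve_c(\CO)=\eta(d_1\cdots d_c)$ depends only on $\CO$. Put
\[\ve(\CO)=\prod_j\ve_{c_j}(\CO)^{c_j-1},\qquad \omega_\lambda=\gamma^{n(\lambda)}\,\eta(-1)^{\sum_j(j-1)\binom{c_j}2}.\]

\begin{theorem}\label{main}
For every separable $p\in\CP_n$, the function $Z_\lambda(p,s)$ is holomorphic at $s=0$. Put $S_\lambda(p)=\omega_\lambda Z_\lambda(p,0)$. Then for every nilpotent orbit $\CO$ of type $\lambda$,
\[\Gamma^{st}_\CO(p)=\ve(\CO)\,S_\lambda(p).\]
\end{theorem}

To state the formula for individual germs, let $X$ have characteristic polynomial $p=p^+p^-$ with $p^\pm$ monic. Put $V^-=\ker p^-(X)$ and
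\[\kappa(X;p^+,p^-)=\eta\big(\det V^-\cdot R(p^-,p^+)\big).\]
Write $\lambda=\lambda^++\lambda^-$ if the columns of $\lambda$ are the columns $c^+$ of $\lambda^+$ together with the columns $c^-$ of $\lambda^-$. In that case put
\[\ve(\CO;\lambda^+,\lambda^-)=\ve(\CO)\,\eta(-1)^A\prod_{c^-}\ve_{c^-}(\CO),\qquad A=\sum_i\binom{\lambda_i^-}2+\sum_{c^+>c^-}(c^+-1)c^-.\]

\begin{theorem}\label{all}
Let $X\in\h(V)$ be regular semisimple, and suppose its characteristic polynomial $p$ has $\rho$ irreducible factors. For every nilpotent orbit $\CO\subset\h(V)$ of type $\lambda$,
\[\Gamma_\CO(X)=2^{-\rho}\sum_{p=p^+p^-}\kappa(X;p^+,p^-)\sum_{\substack{\lambda=\lambda^++\lambda^-\\|\lambda^\pm|=\deg p^\pm}}\ve(\CO;\lambda^+,\lambda^-)\,S_{\lambda^+}(p^+)\,S_{\lambda^-}(p^-).\]
\end{theorem}

For $\lambda=(n-1,1)$, Theorem \ref{main} gives a multiple of $\fp\int_F\eta(p(x))\,dx$, an integral of the kind found by Hales. For two Jordan blocks, the theorem of \cite{T1} is the evaluation of (\ref{Z}) at special $p$. At the same $p$ we evaluate (\ref{Z}) for all hooks $(n-m,1^m)$, which can have any number of Jordan blocks. The answer is given by the traces of Frobenius on exterior powers of $H^1$ of the curve (Theorem \ref{hook}).

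Theorems \ref{main} and \ref{all} imply the conjectures of Assem \cite{As} on stability and endoscopic transfer of nilpotent orbital integrals, with explicit coefficients, for all unitary groups (Corollary \ref{Assem}). Waldspurger proved both for unramified classical groups in large residue characteristic \cite{W2}. For unitary groups, stability also follows from his work \cite{W3} when the residue characteristic is very large. In the ramified case \cite{T1} obtains the coefficients for type $(n-m,m)$ when $m\le2$, and for larger $m$ assuming the conjectures.

The proof starts from W. Zhang's theorem on the Jacquet--Rallis transfer \cite{Z}. It turns stable orbital integrals into orbital integrals on $\mathfrak{gl}_n(F)\times F^n$ twisted by $\eta\circ\det$. The idea of studying unitary endoscopy in this way is due to Xiao \cite{X}. On the linear side $\eta$ can be deformed to $a$. For $s\ne0$ we show by Fourier analysis that the $Z_\lambda$ are a basis of the germs (Section \ref{secmir}). We then return to $s=0$, and match this basis with nilpotent orbits by letting the roots of $p$ gather into clusters (Section \ref{secmain}). The integrand of (\ref{Z}) is a $p$-adic analogue of the screening integrals for Jack polynomials \cite{AMOS}. Weights like $w(f)$ appear in the Selberg integral of Fu and Zhu \cite{FZ}.

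Two things are not done here. We assume $\operatorname{char}F=0$, whereas \cite{T1} also allows $\operatorname{char}F>n$. And for general $\lambda$ we do not reduce (\ref{Z}) to a closed finite expression, even when $p$ has separable reduction.

\section{Notations and setup}\label{term}

Spaces of polynomials carry the Lebesgue measure on coefficients, with $\operatorname{vol}(\oo)=1$. We write $p_X$ for the characteristic polynomial of $X$, and $f_t(x)=t^{\deg f}f(x/t)$. For a function $\Theta$ on $\CP_n$ put $\nabla\Theta(p)=\Theta(p_\pi)$. A {\bf germ} is always taken at $p=x^n$. Put
\[b=a^{-1}|\cdot|^{-1}=\eta\,|\cdot|^{s-1},\qquad \g_j(s)=\mathsf G_F\big(a^{-j}|\cdot|^{1-j}\big).\]
The numbers $\g_j=\g_j(0)$, $j\ge1$, are finite and non-zero. We recall that $\mathsf G_F(\chi)\,\mathsf G_F(\chi^{-1}|\cdot|)=\chi(-1)$.

Let $f$ be separable of degree $m$. For $z\in K_f$ let $\res_f(z)=\tr(z/f')$; this is the coefficient of $x^{m-1}$ in $z$. Give $K_f$ the Lebesgue measure in the basis $1,\dots,x^{m-1}$, and put $\check\phi(z)=\int\phi(y)\psi(\res_f(yz))\,dy$. Tate's functional equation reads
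\begin{equation}\label{Tate}
\int_{K_f}\check\phi(z)\,b(\Nm z)\,dz=w(f)\int_{K_f}\phi(y)\,a(\Nm y)\,dy\qquad(0<\operatorname{Re}s<1).
\end{equation}
Near a coprime pair, $(h,h')\mapsto f=hh'$ is a local isomorphism with Jacobian $|R(h,h')|$. Hence
\begin{equation}\label{mult}
w(f)\,df=a\big(R(h,h')R(h',h)\big)^{-1}\,w(h)\,dh\ w(h')\,dh'.
\end{equation}

We use the following known results. For the first two see \cite{HC}.

\smallskip
{\bf (F1)} The $J(\CO,\cdot)$ are a basis of the invariant distributions supported on the nilpotent cone. The expansion (\ref{Shalika}) holds for all semisimple $X$ with $p_X$ near $x^n$. If $X$ is regular and $\CO$ has type $\lambda$, then $\Gamma_\CO(\sigma X)=|\sigma|^{n(\lambda)}\Gamma_\CO(X)$ for every square $\sigma$. If the eigenvalues of $X$ have the column lengths of $\nu$ as multiplicities, the exponent is $n(\lambda)-n(\nu)$.

{\bf (F2)} Let $X_0$ act by distinct scalars $t_j\in F$ on the summands of $V=\bigoplus V_j$. For each $\varphi$ there is $\varphi_0\in C_c^\infty(\prod\h(V_j))$ such that $\varphi_0(0)=J(X_0,\varphi)$ and $J(X_0+Y,\varphi)=J(Y,\varphi_0)$ for regular semisimple $Y$ near $0$.

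{\bf (F3)} (Rogawski \cite{Ro}.) For $X$ regular elliptic with centralizer $T$, the germ $\Gamma_0(X)$ of the zero orbit is a constant times $|D(p_X)|^{1/2}/\operatorname{vol}(T)$.

{\bf (F4)} (W. Zhang \cite{Z}; see \cite[\S2]{X} for this formulation.) Put $G=\mathrm{GL}_n(F)$ and $\Delta(X,v)=\det(v,Xv,\dots,X^{n-1}v)$. A pair $(X,v)\in\h(V)\times V$ {\bf matches} a triple $(X',v',\xi')\in\mathfrak{gl}_n(F)\times F^n\times(F^n)^*$ if $p_X=p_{X'}$ and $\langle X^iv,v\rangle=\xi'X'^iv'$ for all $i$. On the locus $\det(\xi'X'^{i+j}v')_{0\le i,j<n}\ne0$, matching is a bijection between the $G$-orbits and the union of the $U(V)$-orbits for the two spaces $V$. Given test functions $\varphi_V$ on the two spaces $\h(V)\times V$, there is a test function $\varphi'$ such that for matching orbits in this locus
\[\int_{U(V)}\varphi_V(g\cdot(X,v))\,dg=\eta(\Delta(X',v'))\int_G\varphi'(g\cdot(X',v',\xi'))\,\eta(\det g)\,dg.\]

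\section{Integrals of Selberg type}\label{secsel}

In this section and the next, all degrees and all lengths of tuples are bounded by a fixed integer. We take $|s|<s_0$, where $s_0$ is small in terms of that bound.

Let $\m=(m_1,\dots,m_l)$ be any tuple of non-negative integers. Put $m_0=n$ and $f_0=p\in\CP_n$. For $\Phi\in C_c^\infty(\prod\CP_{m_i})$ define
\[I_\m(p,\Phi)=\int\Phi(f_1,\dots,f_l)\prod_{i=1}^la\big(R(f_i,f_{i-1})\big)\,w(f_i)\,df_i.\]
We denote the point $(x^{m_1},\dots,x^{m_l})$ by $0$, and order tuples componentwise.

\begin{lemma}
$I_\m(p,\Phi)$ converges absolutely for $s\neq0$. It is continuous in $p$ and meromorphic in $s$.
\end{lemma}

\begin{proof}
There are finitely many \'etale algebras $K$ of each degree. On the set where $K_f\cong K$, the measure $|D(f)|^{-1/2}df$ is the image of a Haar measure on $K$. After taking out the gamma factors, we are therefore integrating $a^{\pm1}$ of non-zero polynomials over a compact subset of a vector space. A small negative power of the absolute value of a non-zero polynomial is locally integrable. For the polynomial involving $p$ this is uniform, because for small $\alpha>0$
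\begin{equation}\label{transl}
\sup_{f,p}\int_\oo|R(f(x-t),p)|^{-\alpha}\,dt<\infty,
\end{equation}
the resultant being monic of bounded degree in $t$. By H\"older's inequality the integrands are bounded in $L^2$, locally uniformly in $(p,s)$. The lemma follows.
\end{proof}

Multiplying all roots by $t$ multiplies the integrand, including the measure, by
\[\chi_\m(t)=|t|^{|\m|}a(t)^{Q(\m)},\qquad |\m|=\sum_{i\ge1}m_i,\quad Q(\m)=\sum_{i\ge1}m_i(m_{i-1}-m_i+1).\]
We call $|\m|$ the {\bf degree}. If $\mu_i=m_{i-1}-m_i$ for $1\le i\le l+1$, with $m_{l+1}=0$, then
\begin{equation}\label{Q}
\sum\mu_i=n,\qquad|\m|=\sum(i-1)\mu_i,\qquad Q(\m)=|\m|+\tfrac12\Big(n^2-\sum\mu_i^2\Big).
\end{equation}
Since $s_0$ is small, a larger degree gives a smaller $|\chi_\m(\pi)|$.

\begin{lemma}\label{fp}
There are functions $Z_\m$ on $\CP_n$, continuous in $p$ and meromorphic in $s$, with $\nabla Z_\m=\chi_\m(\pi)Z_\m$ and with the following property. For every $\Phi$,
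\begin{equation}\label{exp}
I_\m(p,\Phi)=\Phi(0)Z_\m(p)+\sum_{\m'<\m}C_{\m'}(\Phi,s)Z_{\m'}(p)
\end{equation}
on a neighborhood of $x^n$ independent of $s$. Near $x^n$ we have $Z_\m=I_\m(\cdot,\Phi_s)$, where $\Phi_s=1$ on a fixed neighborhood of $0$.
\end{lemma}

\begin{proof}
We use induction on $|\m|$. Consider a point $(x^{m_i'}h_i^0)_i\ne0$ with $h_i^0(0)\ne0$, so that $\m'<\m$. Near it, Hensel's lemma gives factorizations $f_i=f_i'h_i$ with $f_i'$ near $x^{m_i'}$ and $h_i$ near $h_i^0$. Suppose $p$ is near $x^n$. Then the resultants of the $h_i$ with $p$ and with the $f'_j$ have constant absolute value and constant sign under $\eta$. By (\ref{mult}), a product test function supported near this point gives a constant multiple of some $I_{\m'}(p,\Phi')$. A partition of unity now proves (\ref{exp}) when $\Phi(0)=0$.

We have $\nabla I_\m(\cdot,\Phi)=\chi_\m(\pi)I_\m(\cdot,\Phi^\pi)$, where $\Phi^\pi((f_i))=\Phi(((f_i)_\pi))$. Hence the germ of $(\nabla-\chi_\m(\pi))I_\m(\cdot,\Phi)$ is a combination of the $Z_{\m'}$ with $\m'<\m$. Let $\Phi_0$ be the characteristic function of the integral polynomials. Then
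\[\prod_{\m'<\m}\frac{\nabla-\chi_{\m'}(\pi)}{\chi_\m(\pi)-\chi_{\m'}(\pi)}\ I_\m(\cdot,\Phi_0)\]
has the form $I_\m(\cdot,\Phi_s)$ with $\Phi_s=1$ near $0$, and its germ is an eigenvector of $\nabla$ with eigenvalue $\chi_\m(\pi)$. Extend it by homogeneity to get $Z_\m$. Finally apply the first paragraph to $\Phi-\Phi(0)\Phi_s$.
\end{proof}

Applying (\ref{exp}) to $\Phi_0$ and $p_{\pi^N}$ shows that $Z_\m$ is the finite part described in the introduction. So $Z_\lambda=Z_\m$ for the tuple $\m$ attached to $\lambda$, and we write $\chi_\lambda=\chi_\m$.

The last sentence of the lemma also gives a recursion. Let $\m^-=(m_2,\dots,m_l)$, and let $\Omega$ be a small compact open neighborhood of $x^{m_1}$. Then $Z_\m$ is the component of degree $|\m|$ in the germ of
\begin{equation}\label{rec}
p\longmapsto\int_\Omega a(R(f,p))\,w(f)\,Z_{\m^-}(f)\,df,
\end{equation}
and all other components have lower degree.

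The same proof defines $H_m(p)=\fp\int_{\CP_m}a(R(f,p))\,df$. It is homogeneous of degree $\binom{m+1}2$, holomorphic at $s=0$, and satisfies the analogue of (\ref{exp}). The first formula below is a form of Dirichlet's integral; compare \cite{FZ}.

\begin{lemma}\label{Dir}
For separable $p$ we have
\[Z_{(1^n)}(p)=\frac{\g_1(s)\cdots\g_n(s)}{w(p)},\qquad Z_{(n-m,1^m)}(p)=\g_1(s)\cdots\g_m(s)\,H_m(p).\]
\end{lemma}

\begin{proof}
By (\ref{rec}), the first formula in degree $m$ implies the second. By induction it remains to show that $H_{n-1}(p)=\g_n(s)/w(p)$. We may assume $p\in\oo[x]$ and $s>0$.

Apply (\ref{Tate}) to $\phi(y)=\psi(-\res_p y)$ restricted to $\pi^{-N}\oo[x]/p$, with $N$ large. The lattice $\oo[x]/p$ is self-dual, so $\check\phi$ is the normalized characteristic function of $1+\pi^N\oo[x]/p$. We get
\[w(p)^{-1}=\int_{y\in\pi^{-N}\oo[x],\ \deg y<n}\psi(-\res_py)\,a(R(p,y))\,dy.\]
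Integrate first along lines through the origin. This leaves an integral of $a(R(p,y))$ over $\mathbb P^{n-1}(F)$, against a locally constant weight independent of $p$. Near the point $x^{n-1}$ we take $y$ monic, and the weight is
\[\int_{|c|\le q^N}\psi(-c)\,a(c)^n|c|^{n-1}\,dc=\g_n(s)^{-1}.\]
Every other point is $x^mh$ with $m<n-1$ and $h(0)\neq0$. By Hensel's lemma as above, it contributes only terms $H_{m'}$ with $m'\le m$ to the germ. Since $w(p)^{-1}$ is homogeneous of degree $\binom n2$, it equals $H_{n-1}(p)/\g_n(s)$.
\end{proof}

Let $\nu$ be a partition of $n$ with columns $c_1\ge\dots\ge c_h$. A {\bf cluster datum} of shape $\nu$ consists of distinct $t_1,\dots,t_h\in F$ and of polynomials $p_j\in\CP_{c_j}$, each with distinct roots in $F$. For $\tau=\pi^{2N}$ with $N$ large, put
\[p^{[N]}(x)=\prod_j(p_j)_\tau(x-t_j).\]

\begin{lemma}\label{cluster}
For $N$ larger than a bound independent of $s$,
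\[Z_\m(p^{[N]})=\sum_{\m^1+\dots+\m^h\le\m}C(\m^1,\dots,\m^h)\prod_j\chi_{\m^j}(\tau)Z_{\m^j}(p_j),\]
with coefficients independent of $N$. If $\sum\m^j=\m$, then with $m^j_0=c_j$,
\[C(\m^1,\dots,\m^h)=\prod_{j\ne j'}a(t_j-t_{j'})^{\sum_{i\ge1}m_i^j(m_{i-1}^{j'}-m_i^{j'})}.\]
\end{lemma}

\begin{proof}
By homogeneity we may take the $t_j$ small. Then $Z_\m=I_\m(\cdot,\Phi_s)$ at $p^{[N]}$, and $\Phi_s=1$ at every tuple whose roots are among the $t_j$. Cut $\Phi_s$ into small pieces. In each piece, split off from $f_i$ the factor whose roots are near $t_j$, say of degree $m_i^j$. By (\ref{mult}) the piece is a constant times a product of integrals $I_{\m^j}$, to which we apply (\ref{exp}). A term with $\sum\m^j=\m$ comes only from the piece containing the tuple $f_i=\prod_j(x-t_j)^{m_i^j}$. Its coefficient is the product of the resultant factors between different clusters.
\end{proof}

\section{Mirabolic orbital integrals}\label{secmir}

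Let $G=\mathrm{GL}_n(F)$ act on $\X_n=\mathfrak{gl}_n(F)\times F^n$, and put $\CS_n=C_c^\infty(\X_n)$. Let $C_p$ be the companion matrix of $p$. The map $(g,p)\mapsto g\cdot(C_p,e_1)$ identifies $G\times\CP_n$ with $\{\Delta\ne0\}$, and $dX\,dv=|\det g|\,dg\,dp$. For $\chi\in\{a,b\}$ and $\Phi\in\CS_n$ define
\[M^\chi(p,\Phi)=\int_G\Phi(g\cdot(C_p,e_1))\,\chi(\det g)|\det g|\,dg=\int_{p_X=p}\int_{F^n}\Phi(X,v)\,\chi(\Delta(X,v))\,dv\,\frac{dX}{dp}.\]
For separable $p$ the orbit $\{p_X=p\}$ is closed and $\Delta(X,\cdot)$ is a multiple of a norm form. So $M^a(p,\Phi)$ is locally constant in such $p$ and holomorphic for $\operatorname{Re}s<1$, while $M^b$ converges for $\operatorname{Re}s>0$. Every element of $C_c^\infty(\CP_n)$ equals $M^a(\cdot,\Phi)$ for some $\Phi$ supported in $\{\Delta\ne0\}$.

In this section $s$ is real and $0<s<s_0$. Let $\CG_n$ be the space of germs of the functions $M^a(\cdot,\Phi)$ on separable polynomials.

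\begin{proposition}\label{basis}
The space $\CG_n$ contains every $Z_\m$. The $Z_\lambda$, for $\lambda$ a partition of $n$, form a basis.
\end{proposition}

\subsection{Two Fourier transforms}
Put
\[\Phi^\vee(X,v)=\int\Phi(X^t,u)\,\psi(u^tv)\,du,\qquad\hat\Phi(Y,v)=\int\Phi(X,v)\,\psi(\tr XY)\,dX.\]
For $X=C_p$, identify $F^n$ with $K_p$, and its dual with $K_p$ through $\res_p$. Then $\Delta(X,v)=\Nm v$ and $\Delta(X^t,u)=\pm\Nm u$. So (\ref{Tate}) and $G$-equivariance give
\begin{equation}\label{Euler}
M^b(p,\Phi^\vee)=\pm\,w(p)\,M^a(p,\Phi),
\end{equation}
with a sign depending only on $n$.

Call a function $\Theta$ on $\CP_n$ {\bf admissible} if $\Theta(p_X)\,b(\Delta(X,v))$ is locally integrable on $\X_n$. It then defines a distribution
\[\langle\Theta,\Phi\rangle=\int\Theta(p)\,M^b(p,\Phi)\,dp.\]

\begin{lemma}\label{trace}
Locally bounded functions and the functions $M^a(\cdot,\Phi)$ are admissible. Moreover
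\[\langle M^a(\cdot,\hat\Phi_1),\Phi_2\rangle=\langle M^a(\cdot,\Phi_1),\hat\Phi_2\rangle.\]
\end{lemma}

\begin{proof}
Formally,
\[\langle M^a(\cdot,\Phi_1),\Phi_2\rangle=\int_G\Big(\int_{\X_n}\Phi_1(g\cdot z)\Phi_2(z)\,dz\Big)a(\det g)|\det g|\,dg.\]
We check absolute convergence on the Cartan cell of $\operatorname{diag}(t_1,\dots,t_n)$. The volume of the cell is $O(\prod_{i<j}\max(|t_i/t_j|,|t_j/t_i|))$. The integral over $X$ is at most a constant times the inverse of this product. The integral over $v$ is $O(\prod\min(1,|t_i|^{-1}))$. Finally, $\sum_{t\in\pi^{\mathbb Z}}\min(1,|t|^{-1})|t|^{1-s}$ converges.

So $M^a(\cdot,\Phi_1)$ is admissible. Hence so is the characteristic function of a compact open set. The identity is Parseval's formula in the inner integral.
\end{proof}

Say that an admissible $\Theta$ has {\bf bandwidth} $B$ if $\langle\Theta,\Phi\rangle=0$ whenever $\hat\Phi$ is supported where $Y$ has an eigenvalue of absolute value $>B$. By Lemma \ref{trace}, each $M^a(\cdot,\Phi)$ has finite bandwidth. The operator $\nabla$ multiplies bandwidth by $|\pi|$. Let $\CD_n$ be the space of admissible functions of bandwidth $0$, modulo null functions.

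\begin{lemma}\label{dim}
(i) The dimensions of $\CG_n$ and $\CD_n$ are at most the number of partitions of $n$.

(ii) Suppose $\Theta$ has finite bandwidth and its germ is killed by a polynomial in $\nabla$ with non-zero constant term. Then this germ is the germ of an element of $\CD_n$.

(iii) Passing to germs identifies $\CD_n$ with $\CG_n$.
\end{lemma}

\begin{proof}
(i) Let $\mathcal N$ be the nilpotent cone. The germ of $M^a(\cdot,\Phi)$ depends only on the restriction of $\Phi$ to $\mathcal N\times F^n$, and only on its class in the coinvariants twisted by $\eta|\det|^{1-s}$. An element $\Theta\in\CD_n$ gives a distribution $\Phi\mapsto\langle\Theta,\hat\Phi\rangle$ on $\mathcal N\times F^n$, equivariant for $\eta|\det|^s$. By \cite{BZ} it suffices to count the orbits that carry an equivariant distribution.

Suppose $F^n=W\oplus W'$ is a $Y$-stable decomposition with $v\in W$ and $W'\ne0$. Then the scalars on $W'$ stabilize $(Y,v)$. Since $s\dim W'\notin\mathbb Z$, no modulus character can cancel our character on them. So the orbit of $(Y,v)$ does not count.

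The orbits are classified in \cite{AH}; we need only the following. Write $F^n=\bigoplus F[x]/x^{h_i}$ and $v=(x^{k_i})_i$ with $0\le k_i\le h_i$. If there is no decomposition as above, then $k_i<h_i$ for all $i$. Also there is no pair $i\ne j$ with $k_i\le k_j$ and $h_i-k_i\ge h_j-k_j$. For otherwise a homomorphism from the $i$-th summand to the $j$-th sends $x^{k_i}$ to $x^{k_j}$, and an automorphism removes the $j$-th component of $v$. After reordering, the sequences $k_i$ and $h_i-k_i-1$ are thus both strictly decreasing. They are the Frobenius coordinates of a partition of $n$.

(ii) Extend the germ to the function $\Theta^\infty$ on $\CP_n$ killed by the same polynomial. On any bounded set, $\Theta^\infty$ is a finite combination of functions $\nabla^j\Theta$ with all $j$ as large as we like. These have arbitrarily small bandwidth. So $\Theta^\infty\in\CD_n$.

(iii) By (i) and (ii), $\CG_n$ embeds in $\CD_n$. For the converse, let $\Theta\in\CD_n$ and consider the linear form $\Phi\mapsto\langle\Theta,\widehat{\Phi^\vee}\rangle$. It determines $\Theta$, and it depends only on $\Phi$ near $\mathcal N\times F^n$.

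Suppose $M^a(\cdot,\Phi)$ has zero germ. After multiplying $\Phi$ by a cutoff function of $p_X$, we may assume $M^a(\cdot,\Phi)=0$. Then $M^b(\cdot,\Phi^\vee)=0$ by (\ref{Euler}), and so $M^b(\cdot,\widehat{\Phi^\vee})=0$ by Lemma \ref{trace}. Hence our linear form factors through $\CG_n$. This gives $\dim\CD_n\le\dim\CG_n$.
\end{proof}

\subsection{The resultant kernel}
The next lemma is the key step.

\begin{lemma}\label{kernel}
Let $m\le n$, $\Phi\in\CS_n$ and $\Phi'\in\CS_m$. The integral
\[\mathcal B=\iint M^b(p,\Phi)\,a(R(f,p))\,M^b(f,\Phi')\,df\,dp\]
converges absolutely. It vanishes unless $p_Y=x^{n-m}p_{-Y'}$ for some $Y$ and $Y'$ occurring in the supports of $\hat\Phi$ and $\hat\Phi'$.
\end{lemma}

\begin{proof}
The function $|\Delta|^{s-1}$ is locally integrable and invariant under adding a scalar to $X$. With (\ref{transl}), this gives absolute convergence even after replacing $\Phi,\Phi',a,b$ by their absolute values. All changes of variables below are therefore justified.

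Let $X'$ be an $m\times m$ matrix with characteristic polynomial $f$, and let $\xi$ be a row vector. To a column vector $u\in F^m$ and to $c\in F^{n-m}$ we attach $(X,v)\in\X_n$. If $m=n$, put $X=X'+u\xi$ and $v=u$. If $m<n$, put $v=e_{m+1}$ and
\[Xe_i=X'e_i+\xi_ie_{m+1}\ \ (i\le m),\qquad Xe_j=e_{j+1}\ \ (m<j<n),\qquad Xe_n=u+\sum_jc_je_{m+j}.\]
In both cases
\[p_X=f\cdot\Big(x^{n-m}-\sum_jc_jx^{j-1}-\xi(x-X')^{-1}u\Big).\]
Put $\Delta'=\Delta(X'^t,\xi^t)$. The map $(u,c)\mapsto p=p_X$ is affine, with Jacobian $|\Delta'|$. Also $\Delta(X,v)=\pm\Delta(X',u)$ and $\Delta(X',u)\Delta'=\pm R(f,p)$, with signs depending only on $m$ and $n$. Finally,
\[\int_G\Phi(g\cdot(X,v))\,b(\det g)|\det g|\,dg=M^b(p,\Phi)\,a(\Delta(X,v)).\]
Since $a(\Delta')^{-1}|\Delta'|^{-1}=b(\Delta')$, these formulas combine to give
\[\mathcal B=\pm\int_G\Psi(\Phi\circ g)\,b(\det g)|\det g|\,dg,\qquad\Psi(\Phi)=\int\Phi(X,v)\,\Phi'(X'^t,\xi^t)\,dX'\,d\xi\,du\,dc.\]
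The hypothesis on the support of $\hat\Phi$ is $G$-invariant. If $m=n$, Parseval's formula in $X'$ shows that $\Psi(\Phi\circ g)=0$ for all $g$ unless $p_Y=p_{-Y'}$ can occur.

Suppose $m<n$. Let $\mathsf U$ be the group of upper unitriangular matrices fixing $e_1,\dots,e_{m+1}$. Let $\mathfrak v$ be the space of matrices supported in the positions $(i,j)$ with $j>m$ and $i\le j$. Let $X_1$ be the value of $X$ at $u=c=0$. Conjugation gives a bijection from $\mathsf U\times\{(u,c)\}$ onto $X_1+\mathfrak v$, as one sees by solving for the columns in turn, and its Jacobian is $1$. So averaging $\Psi$ over $\mathsf U$ replaces the integral over $(u,c)$ by the integral over $X_1+\mathfrak v$.

By Fourier inversion, the latter involves $\hat\Phi$ only at matrices $Y\in\mathfrak v^\perp$. These are block upper triangular, with an $m\times m$ block $Y_1$ and a strictly upper triangular block. Thus $p_Y=x^{n-m}p_{Y_1}$. The integral over $X'$ then produces the factor $\hat\Phi'(-Y_1^t,\xi^t)$. Hence the integrand on $G/\mathsf U$ vanishes unless the stated condition holds.
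\end{proof}

\begin{lemma}\label{member}
Every $Z_\m$ lies in $\CG_n$.
\end{lemma}

\begin{proof}
We use induction on the length of $\m$, for all $n$ at once. The empty tuple gives the constant $1$. By induction and (\ref{Euler}), the function $1_\Omega\,w\,Z_{\m^-}$ on $\CP_{m_1}$ equals $M^b(\cdot,\Phi')$ for some $\Phi'$, if $\Omega$ is small.

By Lemma \ref{kernel}, the function (\ref{rec}) has finite bandwidth. If $m_1>n$, we use that lemma with the two sides exchanged. By Lemmas \ref{fp} and \ref{dim}, the germ of (\ref{rec}) agrees almost everywhere with an element of $\CG_n$. By continuity they agree at all separable $p$. Since $\CG_n$ is stable under $\nabla$, it contains the top component $Z_\m$.
\end{proof}

\subsection{Separating the partitions}
Fix a cluster datum of shape $\nu$. Put $\theta_\nu=\prod_j\chi_{(1^{c_j})}(\pi^2)$ and
\[\ell_\nu(s)=\prod_jZ_{(1^{c_j})}(p_j,s)\prod_{j<j'}a(t_j-t_{j'})^{c_jc_{j'}-\binom{c_{j'}+1}2}\,a(t_{j'}-t_j)^{\binom{c_{j'}}2}.\]
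The $p_j$ are split, so by Lemma \ref{Dir} the function $\ell_\nu$ is holomorphic and non-zero for $|s|<s_0$.

\begin{lemma}\label{sep}
Assume Proposition \ref{basis} in degrees less than $n$. If $n(\lambda)=n(\nu)$, then for large $N$
\[Z_\lambda(p^{[N]})=\delta_{\lambda\nu}\,\ell_\nu(s)\,\theta_\nu^N+\cdots.\]
The omitted terms are multiples of $q^{-2N(d-sQ)}$, where $d$ and $Q$ are bounded integers and $0\le d<n(\nu)$.
\end{lemma}

\begin{proof}
If $\nu=(1^n)$ then $\lambda=\nu$, and we use Lemma \ref{Dir}. Otherwise all $c_j<n$.

In degree $c<n$, a non-zero $Z_\m$ must have the same $\nabla$-eigenvalue as $Z_{\lambda'}$ for some partition $\lambda'$ of $c$. Since $s$ is small and non-zero, the two have the same degree and the same $Q$. In particular $|\m|\le\binom c2$. If equality holds, then $\lambda'=(1^c)$, and (\ref{Q}) gives $\sum\mu_i^2=\sum\mu_i$. So every $\mu_i$ is $0$ or $1$, and $\sum(i-1)\mu_i=\binom c2$ forces $\mu=(1^c)$.

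Now apply Lemma \ref{cluster}. Its terms have degree at most $n(\lambda)=\sum\binom{c_j}2$. By the above, a non-zero term of this degree has $m_i^j=\max(c_j-i,0)$ for all $i,j$, and $\sum\m^j$ is the tuple of $\lambda$. This happens exactly when $\lambda=\nu$, and the coefficient is then $\ell_\nu(s)$.
\end{proof}

We turn this into a linear form. For a function $\Theta$ consider the double sequence $\Theta((p^{[N]})_{\pi^{2M}})$. Apply the product of the following operators, built from the shifts $\nabla_M$ and $\nabla_N$:
\[\frac{\nabla_M-\chi_\lambda(\pi^2)}{\chi_\nu(\pi^2)-\chi_\lambda(\pi^2)}\quad(n(\lambda)\ne n(\nu)),\qquad\frac{\nabla_N-q^{-2(d-sQ)}}{\theta_\nu-q^{-2(d-sQ)}}\quad(0\le d<n(\nu),\ |Q|\le Q_0).\]
Here $Q_0$ is the bound in Lemma \ref{sep}. Evaluate at some large $(M,N)$, divide by $\chi_\nu(\pi^2)^M\theta_\nu^N$, and call the result $L_\nu^s\Theta$.

So $L^s_\nu$ is a finite combination of evaluations at separable polynomials as close to $x^n$ as we wish. Its coefficients are holomorphic for $|s|<s_0$. By Lemma \ref{sep},
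\begin{equation}\label{dual}
L^s_\nu Z_\lambda=\delta_{\lambda\nu}\,\ell_\nu(s).
\end{equation}
Hence the germs of the $Z_\lambda$ are linearly independent. With Lemmas \ref{dim} and \ref{member}, this proves Proposition \ref{basis} by induction on $n$.

\section{Main computation}\label{secmain}

\subsection{Passage to the linear side}
Write $M^\eta$ for $M^a$ at $s=0$. For $p^\pm\in\CP_{n^\pm}$ with $n^++n^-=n$ and $p=p^+p^-$ separable, put
\[J^\kappa(p^+,p^-,\varphi)=\sum_{X}\kappa(X;p^+,p^-)\,J(X,\varphi),\]
where $X$ runs over the classes in $\h(V)$ with $p_X=p$. For $n^-=0$ this is the stable orbital integral $J^{st}(p,\varphi)$. The following is a variant of Xiao's argument in \cite{X}.

\begin{lemma}\label{JR}
For each $\varphi\in C_c^\infty(\h(V))$ there is $\Phi\in\CS_{n^+}\otimes\CS_{n^-}$ such that $J^\kappa(p^+,p^-,\varphi)=(M^\eta\otimes M^\eta)(p^+,p^-,\Phi)$.
\end{lemma}

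\begin{proof}
Apply (F4) to $\varphi_V=\varphi\otimes\phi$ with $\int_V\phi=1$, and to the zero function on the other hermitian space. Fix $p$, and let $y\in F^n$ be the vector of invariants $\langle X^iv,v\rangle$, $0\le i<n$.

On both sides, the measure on the fiber over $p$ is $dg\,dy$ up to a constant independent of $p$. Indeed, the Jacobian can be computed over $\bar F$ with $X$ diagonal. The orbit of $X$ contributes $|D(p)|^{1/2}$, and the passage from the products $\xi_iv_i$ to $y$ contributes $|D(p)|^{-1/2}$.

Use superscripts $\pm$ for components along $\ker p^\pm(X)$. The sign $\eta(\det V^-)$ is $\eta$ of the Hankel determinant $\det(\langle X^{i+j}v^-,v^-\rangle)_{0\le i,j<n^-}$, which is a function of $y$. On the linear side this determinant is $\Delta(X^-,v^-)\Delta((X^-)^t,(\xi^-)^t)$. Multiply the identity in (F4) by $\kappa$ and integrate over $y$. On the unitary side we get a constant times $J^\kappa(p^+,p^-,\varphi)$.

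On the linear side we get the integral of $\varphi'$ over the fiber, against a weight that transforms by $\eta\circ\det$. For block diagonal $X$ we have $\Delta(X,v)=\pm R(p^-,p^+)\Delta(X^-,v^-)\Delta(X^+,v^+)$. So the weight there is
\[\pm\,\eta\big(\Delta(X^+,v^+)\big)\,\eta\big(\Delta((X^-)^t,(\xi^-)^t)\big).\]
This is invariant under the unipotent radical of the parabolic subgroup stabilizing $\ker p^-(X)$. Now apply the Iwasawa decomposition for that parabolic subgroup. We obtain the lemma, where $\Phi$ is a multiple of the $\eta\circ\det$-twisted average of $\varphi'$ over $\mathrm{GL}_n(\oo)$, integrated over the off-diagonal block of $X$ and over $v^-$ and $\xi^+$.
\end{proof}

\subsection{Germs near a singular element}
Fix a cluster datum of shape $\nu$. A class with characteristic polynomial $p^{[N]}$ has the form $X=\bigoplus(t_j+\tau Y_j)$ on $V=\bigoplus V_j$, where $\dim V_j=c_j$ and $p_{Y_j}=p_j$. Put $X_0=\bigoplus t_j$. By (F1) and (F2), for large $N$ the germ $\Gamma_\CO(X)$ is a polynomial in $|\tau|$ of degree at most $n(\nu)$. The coefficient of $|\tau|^{n(\nu)}$ is
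\begin{equation}\label{top}
\Gamma_\CO(X_0)\prod_j\Gamma_0(Y_j).
\end{equation}
We call it the {\bf top coefficient}. We compute its two factors in turn.

\begin{lemma}\label{sheet}
Let $\CO$ have type $\lambda$ with $n(\lambda)\le n(\nu)$. Then $\Gamma_\CO(X_0)=1$ if $\lambda=\nu$ and
\begin{equation}\label{disc}
\eta(\det V_j)=\ve_{c_j}(\CO)\prod_{j'\ne j}\eta(t_j-t_{j'})^{\min(c_j,c_{j'})}\qquad\text{for all }j.
\end{equation}
Otherwise $\Gamma_\CO(X_0)=0$.
\end{lemma}

\begin{proof}
Fix $e\in\CO$. Let $\varphi$ be the characteristic function of a small neighborhood of $e$, meeting no other nilpotent orbit of dimension at most $\dim\CO$. Let $\sigma$ be a small square. By (F1), the part of $J(\sigma X_0,\varphi)$ of degree $n(\lambda)-n(\nu)$ in $|\sigma|$ is $\Gamma_\CO(X_0)J(\CO,\varphi)$.

Suppose $\lambda\ne\nu$. Since $n(\lambda)\le n(\nu)$, the orbit $\CO$ is not in the closure of the nilpotent elements of type $\nu$. So $e^i$ has rank greater than $\sum_{j>i}c_j$ for some $i$. On the orbit of $\sigma X_0$, the operator $\prod_{j\le i}(X-\sigma t_j)$ has rank exactly $\sum_{j>i}c_j$. So this orbit stays away from $e$ as $\sigma\to0$, and $\Gamma_\CO(X_0)=0$.

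Suppose $\lambda=\nu$. By the case just treated, $J(\sigma X_0,\varphi)=\Gamma_\CO(X_0)J(\CO,\varphi)$. Put $P_i=\prod_{j\le\nu_i}(x-\sigma t_j)$. Let $e_\sigma$ be multiplication by $x$ on $\bigoplus E[x]/P_i$, with the form $\sum d_i\res_{P_i}(u_i\bar v_i)$. The Gram matrix is continuous in $\sigma$. So we can identify these spaces with $V$ in such a way that $e_\sigma\to e$. The eigenspace of $e_\sigma$ for $\sigma t_j$ has the diagonal form with entries $d_i/P_i'(\sigma t_j)$, $i\le c_j$. Hence $e_\sigma$ is conjugate to $\sigma X_0$ exactly when (\ref{disc}) holds.

Let $X\in\h(V)$ be near $e$ and conjugate to $e_\sigma$ under $\mathrm{GL}(V)$. Then $P_i(X)$ is near $e^{\nu_i}$ and has the same rank, so their kernels are close. Choosing generators in these kernels gives $X=ge_\sigma g^{-1}$ with $g$ near $1$. Now $g^*g$ commutes with $e_\sigma$, and we may replace $g$ by the unitary operator $g(g^*g)^{-1/2}$.

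So $J(\sigma X_0,\varphi)=0$ if (\ref{disc}) fails. If it holds, the orbit of $\sigma X_0$ meets the support of $\varphi$ in conjugates of $e_\sigma$ by elements near $1$. The stabilizer of $e_\sigma$ has constant dimension, also at $\sigma=0$. These pieces and their symplectic forms therefore vary continuously in $\sigma$, and $J(\sigma X_0,\varphi)\to J(\CO,\varphi)$.
\end{proof}

\begin{lemma}\label{zero}
If $p$ has distinct roots in $F$, then the stable germ of the zero orbit of $\h(V)$ is
\[\Gamma^{st}_0(p)=\gamma^{\binom n2}\,\eta(\det V)^{n-1}\,Z_{(1^n)}(p,0).\]
\end{lemma}

\begin{proof}
By (F3), $\Gamma_0^{st}(p)=\alpha_V|D(p)|^{1/2}$ for such $p$, with a constant $\alpha_V$. At $s=0$ we have $w(p)=\g_1^n\,\eta(-1)^{\binom n2}|D(p)|^{-1/2}$. So by Lemma \ref{Dir} we must show that
\[\alpha_V=\gamma^{-\binom n2}\,\eta(\det V)^{n-1}\prod_{j=1}^n\frac{\g_j}{\g_1}.\]
This is clear for $n=1$. For $n\ge2$, use (\ref{top}) with clusters of sizes $n-1$ and $1$, placed at $0$ and $t$. It gives
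\[\alpha_V|t|^{n-1}=\sum_{V=V'\oplus\langle d\rangle}\alpha_{V'}\,\Gamma_0(0_{V'}\oplus t),\]
a sum over the two classes of $d$.

Let $W$ be $V$ with its form multiplied by $t/d$. By (\ref{quadric}), for $X_0=0_{V'}\oplus t$ we have
\[J(X_0,\varphi)=\frac\gamma{2\g_1}\int_F\psi(-ut)\int_W\varphi(vv^*)\,\psi(u\langle v,v\rangle)\,dv\,du.\]
For large $|u|$ the inner integral is $\varphi(0)\gamma^n\eta(\det W)\eta(u)^n|u|^{-n}$. Let $t$ tend to $0$ in its square class, keeping $W$ fixed. The double integral is then a constant plus
\[\varphi(0)\,\gamma^n\,\eta(\det W)\,\g_n\,\eta(-t)^n|t|^{n-1}.\]
Since $\eta(\det W)=\eta(\det V)\eta(td)^n$ and $\gamma^2=\eta(-1)$, we find
\[\Gamma_0(X_0)=\frac{\gamma^{1-n}\g_n}{2\g_1}\,\eta(\det V)\,\eta(d)^n\,|t|^{n-1}.\]
The formula for $\alpha_V$ follows by induction.
\end{proof}

Combine (\ref{top}) with the two lemmas. For $\CO$ of type $\lambda$ with $n(\lambda)\le n(\nu)$, the top coefficient of $\Gamma^{st}_\CO(p^{[N]})$ is $0$ if $\lambda\ne\nu$. If $\lambda=\nu$ it is
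\begin{equation}\label{topst}
\ve(\CO)\,\gamma^{n(\nu)}\prod_jZ_{(1^{c_j})}(p_j,0)\prod_{j<j'}\eta(t_j-t_{j'})^{(c_j-1)c_{j'}}=\ve(\CO)\,\omega_\nu\,\ell_\nu(0).
\end{equation}

\subsection{Proof of Theorem \ref{main}}
Let $\Phi\in\CS_n$. By Proposition \ref{basis}, for each small real $s>0$ we have
\begin{equation}\label{germs}
M^a(p,\Phi)=\sum_\lambda C_\lambda(s,\Phi)\,Z_\lambda(p,s)
\end{equation}
for separable $p$ in a neighborhood of $x^n$. There is a countable basis of neighborhoods, so one neighborhood works for uncountably many $s$. For these $s$, (\ref{dual}) gives
\[C_\nu(s,\Phi)=L^s_\nu M^a(\cdot,\Phi)/\ell_\nu(s).\]
The right side is holomorphic for $|s|<s_0$. With these coefficients, (\ref{germs}) is therefore an identity of meromorphic functions of $s$.

Now let $\varphi\in C_c^\infty(\h(V))$. By Lemma \ref{JR}, choose $\Phi$ with $J^{st}(\cdot,\varphi)=M^\eta(\cdot,\Phi)$. At $s=0$ the form $L_\nu^0$ picks out the part of degree $n(\nu)$ of a germ and takes its top coefficient. So (\ref{Shalika}) and (\ref{topst}) give
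\begin{equation}\label{coef}
C_\nu(0,\Phi)=\omega_\nu\sum_{\CO\text{ of type }\nu}\ve(\CO)\,J(\CO,\varphi).
\end{equation}

Every partition $\nu$ occurs in one of the two spaces $\h(V)$. By (F1) and (\ref{coef}), we can thus choose functions $\Phi_\nu$ for which the matrix $(C_\lambda(0,\Phi_\nu))$ is invertible. Solving (\ref{germs}) for the $Z_\lambda(p,s)$ shows that they are holomorphic at $s=0$. This holds first for $p$ near $x^n$, and then for all separable $p$ by homogeneity.

We may now put $s=0$ in (\ref{germs}). Using (\ref{coef}), we obtain near $x^n$
\begin{equation}\label{stexp}
J^{st}(p,\varphi)=\sum_\lambda S_\lambda(p)\sum_{\CO\text{ of type }\lambda}\ve(\CO)\,J(\CO,\varphi).
\end{equation}
The $J(\CO,\cdot)$ are linearly independent, so this proves the theorem.\qed

\medskip
The proof also shows that the germ of every $M^\eta(\cdot,\Phi)$ is a combination of the $S_\lambda$. By (\ref{dual}) at $s=0$, the germs of the $S_\lambda$ are linearly independent.

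\subsection{Proof of Theorem \ref{all}}
Let $\CO$ have type $\lambda$, and put $\Gamma^\kappa_\CO(p^+,p^-)=\sum_X\kappa(X;p^+,p^-)\Gamma_\CO(X)$. We claim that
\begin{equation}\label{kappa}
\Gamma_\CO^\kappa(p^+,p^-)=\sum_{\lambda=\lambda^++\lambda^-}\ve(\CO;\lambda^+,\lambda^-)\,S_{\lambda^+}(p^+)\,S_{\lambda^-}(p^-).
\end{equation}

Apply Lemma \ref{JR} to a function $\varphi$ whose only non-zero nilpotent orbital integral is that over $\CO$. By homogeneity, $\Gamma^\kappa_\CO$ is a combination of the products $S_{\lambda^+}(p^+)S_{\lambda^-}(p^-)$ with $n(\lambda^+)+n(\lambda^-)=n(\lambda)$.

To find the coefficient of a pair $(\nu^+,\nu^-)$, take cluster data of shapes $\nu^+$ and $\nu^-$ with all the $t_j$ distinct. Together they form a datum of shape $\nu=\nu^++\nu^-$, and $n(\nu)=n(\lambda)$. Compare top coefficients. By Theorem \ref{main} and the statement before (\ref{topst}), a product contributes only if $n(\lambda^\pm)\ge n(\nu^\pm)$ for both signs. Then both are equalities, and so $\lambda^\pm=\nu^\pm$. By Lemma \ref{sheet}, the top coefficient of $\Gamma_\CO^\kappa$ vanishes unless $\nu=\lambda$.

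If $\nu=\lambda$, that top coefficient is (\ref{topst}) multiplied by
\[\prod_{j\in\nu^-}\eta(\det V_j)\prod_{j\in\nu^-,\ j'\in\nu^+}\eta(t_j-t_{j'})^{c_jc_{j'}},\]
with $\eta(\det V_j)$ given by (\ref{disc}). Divide by the top coefficients of $S_{\nu^+}$ and $S_{\nu^-}$, which are also given by (\ref{topst}). What remains is $\ve(\CO)\prod_{c^-}\ve_{c^-}(\CO)$ times one sign for each pair of columns:
\begin{itemize}
\item two columns of $\nu^+$ give $1$;
\item two columns $c,c'$ of $\nu^-$ give $\eta(-1)^{\min(c,c')}$;
\item a mixed pair gives $\eta(-1)^{(c^+-1)c^-}$ if $c^+>c^-$, and $1$ otherwise.
\end{itemize}
The sum of $\min(c,c')$ over the pairs of columns of $\nu^-$ is $\sum_i\binom{\nu_i^-}2$. This proves (\ref{kappa}).

A class $X$ with characteristic polynomial $p$ is determined by the signs $\eta(\det\ker P(X))$, where $P$ runs over the irreducible factors of $p$; see \cite[\S3]{X}. Hence $\sum_{p=p^+p^-}\kappa(X;p^+,p^-)\kappa(X';p^+,p^-)$ is $2^\rho$ if $X$ and $X'$ are conjugate, and $0$ otherwise. Theorem \ref{all} follows from (\ref{kappa}).\qed

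\section{Stability and endoscopic transfer of nilpotent orbits}\label{secendo}

A distribution on $\h(V)$ is {\bf stable} if it kills every $\varphi$ with $J^{st}(\cdot,\varphi)=0$. Let $\h^\pm$ be the spaces of self-adjoint operators for quasi-split unitary groups in $n^\pm$ variables. A test function $\varphi^H$ on $\h^+\times\h^-$ is a {\bf transfer} of $\varphi$ if its stable orbital integrals equal $J^\kappa(p^+,p^-,\varphi)$ whenever $p^+p^-$ is separable. Up to a constant, $\kappa$ is the Langlands--Shelstad transfer factor without its discriminant term \cite[Chap.~X]{W2}, \cite[\S3]{X}. Put
\[J_\lambda=\sum_{\CO\subset\h(V)\text{ of type }\lambda}\ve(\CO)\,J(\CO,\cdot).\]

\begin{corollary}\label{Assem}
Let $E/F$ and the residue characteristic be arbitrary.

(i) The $J_\lambda$, for the types $\lambda$ occurring in $\h(V)$, form a basis of the stable distributions supported on the nilpotent cone.

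(ii) If $\varphi^H$ is a transfer of $\varphi$, then
\[(J_{\lambda^+}\otimes J_{\lambda^-})(\varphi^H)=\sum_{\CO\text{ of type }\lambda^++\lambda^-}\ve(\CO;\lambda^+,\lambda^-)\,J(\CO,\varphi).\]
\end{corollary}

\begin{proof}
By (\ref{stexp}) and the independence of the $S_\lambda$, the germ of $J^{st}(\cdot,\varphi)$ vanishes if and only if all $J_\lambda(\varphi)$ vanish. So each $J_\lambda$ is stable. Conversely, suppose all $J_\lambda(\varphi)$ vanish. Multiplying $\varphi$ by a cutoff function of $p_X$, we can arrange that $J^{st}(\cdot,\varphi)=0$ without changing $\varphi$ near the nilpotent cone. So every stable distribution supported on that cone kills $\varphi$. This proves (i).

For (ii), expand the definition of transfer using (\ref{stexp}) and (\ref{kappa}), and compare the coefficients of $S_{\lambda^+}(p^+)S_{\lambda^-}(p^-)$.
\end{proof}

The type $\lambda^++\lambda^-$ is that of the induced orbit, as Assem predicted. Corollary \ref{Assem} thus proves the two conjectures assumed in \cite[\S5]{T1}, for $F$ of characteristic $0$.

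\section{Ramified unitary groups and hyperelliptic curves}\label{sechyp}

We now specialize to the elements of \cite{H2,T1}. So $q$ is odd, $E=F(\pi^{1/2})$, and $\tilde T=\pi^{-1/2}X$, where $p=p_X\in\oo[x]$ has separable reduction $\bar p$. Let $C$ be the smooth projective curve $y^2=\bar p(x)$, and put
\[L(u)=\sum_mL_mu^m=\det\big(1-u\operatorname{Frob}\mid H^1(C_{\bar k},\mathbb Q_\ell)\big).\]
We write $\tilde\Gamma_\CO=q^{3n(\lambda)/2}\Gamma_\CO$ for the germs in the normalization of \cite{T1}; see Appendix \ref{norm}.

\begin{theorem}\label{hook}
Let $\CO$ have type $(n-m,1^m)$ with $1\le m\le n-1$. Put
\[B_m=\eta(-1)^{\lfloor(m+1)^2/4\rfloor}\,q^{\lfloor(m-1)^2/4\rfloor}\prod_{1\le i\le m/2}\frac{1-q^{2i}}{q^{2i-1}-1}.\]
Then
\[\tilde\Gamma^{st}_\CO(\tilde T)=\ve(\CO)\,B_m\cdot\begin{cases}L_m&\text{if $n$ is odd,}\\[2pt]L_m-\dfrac{q^{m+1}-1}{q^m-1}\,L_{m-1}&\text{if $n$ is even.}\end{cases}\]
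\end{theorem}

\begin{proof}
By Theorem \ref{main} and Lemma \ref{Dir},
\[\tilde\Gamma^{st}_\CO(\tilde T)=\ve(\CO)\,q^mH_m(p)\prod_{j=1}^mq^{3j/2-1}\gamma^j\g_j,\]
with $H_m$ taken at $s=0$. For odd $j$ we have $\g_j=q^{1-j}\g_1$, and $\g_1=\gamma q^{-1/2}$ by Appendix \ref{norm}. For even $j$ we have $\g_j=(1-q^{-j})/(1-q^{j-1})$. So the product is $B_m$.

To compute $H_m(p)$, write $f=f'f''$, where $f'$ is integral of degree $j$ and $f''$ has no integral root. Put $c=f''(0)$. Then $df=|c|^jdf'\,df''$ and $\eta(R(f'',p))=\eta(\pm c)^n$.

Let $\chi$ be the quadratic character of $k^\times$, extended by zero. If $\bar f'$ is prime to $\bar p$, then $\eta(R(f',p))=\chi(R(\bar f',\bar p))$. Otherwise let $P$ be an irreducible factor of $p$ whose reduction divides $\bar f'$. On the residue class of $f'$, the element $f'\bmod P$ is uniformly distributed in $\pi\oo[x]/P$, and these elements are independent for the various $P$. Since $\eta\circ\Nm$ is ramified on $K_P$, this residue class contributes $0$. So the integral over $f'$ is $q^{-j}A_j$, where $A_j=\sum\chi(R(\bar f',\bar p))$, summed over the monic $\bar f'$ of degree $j$. By the Euler product, $\sum A_ju^j$ is $L(u)$ if $n$ is odd, and $(1-u)L(u)$ if $n$ is even.

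Suppose $j<m$. The conditions on $f''$ are that $|c|>1$ and that the other coefficients are smaller than $|c|$. If $n$ is odd, the integral over each shell $|c|=q^i$ vanishes. If $n$ is even, the shell contributes $(q-1)q^{j-m}q^{im}$ until the cutoff intervenes. With the cutoff, the sum over $i$ is piecewise geometric, and all its end terms except the one at $i=1$ grow with $N$. So its finite part is $-q^j(q-1)/(q^m-1)$.

Thus $q^mH_m(p)=L_m$ for odd $n$. For even $n$ we have $A_m=L_m-L_{m-1}$ and $\sum_{j<m}A_j=L_{m-1}$, so
\[q^mH_m(p)=L_m-L_{m-1}-\frac{q^m(q-1)}{q^m-1}\,L_{m-1}.\qedhere\]
\end{proof}

If $\lambda$ is a hook, or has at most two rows, then so are $\lambda^+$ and $\lambda^-$. Hence Theorem \ref{all}, together with Theorem \ref{hook} and the stable formula of \cite{T1}, expresses every individual germ of these types through the Frobenius eigenvalues of the curves $y^2=\bar p^\pm(x)$. For two rows and even $n$, \cite{T1} obtains only the sum of the germs over an orbit of the adjoint group.

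\begin{remark}
For $m=1$, Theorem \ref{hook} is the subregular formula of \cite{H2,T1}. Here is a second check, which is not used above and which shows how the poles in (\ref{Z}) cancel. Let $n=2g+1$, $\lambda=(n-2,2)$ and $z=q^{-2s}$. A direct computation shows that the integral and the non-integral $f_1$ contribute, respectively,
\[\frac{L_2-q}{q^3z}+\frac{q-1}{q^2(1-z)}\qquad\text{and}\qquad\frac{(q-1)(qz-1)z^{g-1}}{q^2(1-z)(1-qz^g)}.\]
The sum tends to $q^{-3}(L_2-gq)$ as $z\to1$. So $\tilde\Gamma_\CO^{st}(\tilde T)=L_2-gq$, which is the number $a_2(T)$ of \cite{T1}.
\end{remark}

\appendix
\section{Normalization of measures}\label{norm}

Choose $\iota\in E^\times$ of trace zero, and identify $\h(V)$ with the dual of $\operatorname{Lie}U(V)$ by the pairing $\tr(\iota X\xi)$. Every orbit in $\h(V)$ then has a symplectic form, and hence a measure that is self-dual for $\psi$ on each tangent space. On an orbit of dimension $d$ we multiply this measure by $|\Nm\iota|^{-d/4}$. The result does not depend on $\iota$, and it defines $J(X,\cdot)$ and $J(\CO,\cdot)$.

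At a semisimple $X$, this measure is $|\det\operatorname{ad}X|^{-1/2}$ times the self-dual measure for $\psi(\tr YY')$ on the tangent space, the determinant being taken modulo the centralizer. So it is compatible with descent as in (F2). On regular orbits it is the fiber measure $dX/dp$.

The norm carries the self-dual measure of $E$ to $\beta(1+\eta(y))\,dy$ for some $\beta>0$. Taking Fourier transforms gives $\gamma=\beta\,\mathsf G_F(\eta|\cdot|)$, that is, $\beta=\g_1/\gamma$. In the setting of Section \ref{sechyp} we have $\beta=\operatorname{vol}(\oo_E)=q^{-1/2}$.

For $v$ in a hermitian space $W$, let $vv^*$ be the operator $u\mapsto\langle u,v\rangle v$. If $\langle v_0,v_0\rangle=t\neq0$, then
\begin{equation}\label{quadric}
J(v_0v_0^*,\varphi)=\frac1{2\beta}\int_W\varphi(vv^*)\,\delta(\langle v,v\rangle-t)\,dv,
\end{equation}
where $dv$ is self-dual. Indeed, both sides are invariant measures on the orbit. At $v_0v_0^*$, each is $|t|^{1-n}$ times the self-dual measure on the off-diagonal block.

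Finally, \cite{T1} uses the symplectic measures for the trace form and an additive character of conductor $\pi\oo$. Under $\tilde T=\pi^{-1/2}X$ these are our measures for $\iota=\pi^{-3/2}$, before the rescaling. So they are $q^{3d/4}$ times ours. An orbit of type $\lambda$ has dimension $2n(\lambda)$ less than a regular orbit, which gives $\tilde\Gamma_\CO=q^{3n(\lambda)/2}\Gamma_\CO$.

\begin{thebibliography}{99}
\bibitem{AH} P. Achar and A. Henderson, Orbit closures in the enhanced nilpotent cone, Adv. Math. 219 (2008).
\bibitem{As} M. Assem, On stability and endoscopic transfer of unipotent orbital integrals on $p$-adic symplectic groups, Mem. Amer. Math. Soc. 134 (1998).
\bibitem{AMOS} H. Awata, Y. Matsuo, S. Odake and J. Shiraishi, Excited states of the Calogero--Sutherland model and singular vectors of the $W_N$ algebra, Nuclear Phys. B 449 (1995).
\bibitem{BZ} I. Bernstein and A. Zelevinsky, Representations of the group $GL(n,F)$ where $F$ is a non-archimedean local field, Russian Math. Surveys 31 (1976).
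\bibitem{FZ} Z. Fu and Y. Zhu, Selberg integral over local fields, arXiv:1810.01694.
\bibitem{H1} T. Hales, The subregular germ of orbital integrals, Mem. Amer. Math. Soc. 99 (1992).
\bibitem{H2} T. Hales, Hyperelliptic curves and harmonic analysis (why harmonic analysis on reductive $p$-adic groups is not elementary), Contemp. Math. 177 (1994).
\bibitem{HC} Harish-Chandra, Admissible invariant distributions on reductive $p$-adic groups, notes by S. DeBacker and P. Sally, Univ. Lecture Ser. 16, Amer. Math. Soc., 1999.
\bibitem{KT} O. Kivinen and C.-C. Tsai, Shalika germs for tamely ramified elements in $GL_n$, arXiv:2209.02509.
\bibitem{LS} R. Langlands and D. Shelstad, On principal values on $p$-adic manifolds, Lecture Notes in Math. 1041, Springer, 1984.
\bibitem{Ro} J. Rogawski, An application of the building to orbital integrals, Compositio Math. 42 (1981).
\bibitem{Sh} J. Shalika, A theorem on semi-simple $p$-adic groups, Ann. of Math. 95 (1972).
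\bibitem{T1} C.-C. Tsai, A formula for certain Shalika germs of ramified unitary groups, Compositio Math. 153 (2017); arXiv:1506.08335.
\bibitem{T2} C.-C. Tsai, Inductive structure of Shalika germs and affine Springer fibers, arXiv:1512.00445.
\bibitem{W1} J.-L. Waldspurger, Sur les germes de Shalika pour les groupes lin\'eaires, Math. Ann. 284 (1989).
\bibitem{W2} J.-L. Waldspurger, Int\'egrales orbitales nilpotentes et endoscopie pour les groupes classiques non ramifi\'es, Ast\'erisque 269 (2001).
\bibitem{W3} J.-L. Waldspurger, Sur la stabilit\'e des int\'egrales orbitales nilpotentes, arXiv:2109.02373.
\bibitem{X} J. Xiao, Endoscopic transfer for unitary Lie algebras, arXiv:1802.07624.
\bibitem{Z} W. Zhang, Fourier transform and the global Gan--Gross--Prasad conjecture for unitary groups, Ann. of Math. 180 (2014).
\end{thebibliography}

\end{document}
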